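\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\chil}{\chi_{\ell}}
\newcommand{\chip}{\chi_{OL}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\claim}[2]{\medskip\noindent{\bf Claim #1.}~{\it #2}~~}

\begin{document}
\title{Online list-coloring arbitrary graphs with $\Delta-1$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every graph $G$ with $\omega(G)<\Delta(G)$ and $\Delta(G)\ge 45$ has online list chromatic number at most $\Delta(G)-1$. Cranston and Rabern obtained this bound for quasi-line graphs with $\Delta(G)\ge 69$. For the usual list chromatic number, we show that $\Delta(G)\ge 30$ suffices, again for all graphs.
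\end{abstract}

\section{Introduction}
By Brooks' Theorem, a graph with maximum degree $\Delta\ge3$ needs $\Delta+1$ colors only if it contains $K_{\Delta+1}$. Borodin and Kostochka~\cite{BK} predicted that when $\Delta\ge 9$, it needs $\Delta$ colors only if it contains $K_\Delta$. Reed~\cite{Reed} confirmed this for $\Delta\ge10^{14}$. Very recently Wang~\cite{Wang}, and independently Rabern and Vlessis~\cite{RV}, proved it in full. Their proofs split the graph into two parts that receive disjoint palettes, and this step is unavailable for lists. The following stronger statements (see \cite{CR13,CR16}) remain open.

\begin{conj}\label{conj}
If $\Delta(G)\ge9$ and $\omega(G)<\Delta(G)$, then $\chil(G)\le\Delta(G)-1$, and even $\chip(G)\le\Delta(G)-1$.
\end{conj}

Choi, Kierstead, and Rabern~\cite{CKR} proved the bound on $\chil$ for $\Delta\ge10^{20}$. Dvo\v{r}\'ak, Kang, and Mik\v{s}an\'ik~\cite{DKM} lowered this to $3\cdot10^9$, even for correspondence coloring. For $\Delta\ge69$, Cranston and Rabern~\cite{CR17} proved the bound on $\chip$ for quasi-line graphs, and deduced the bound on $\chil$ for claw-free graphs. We remove both structural hypotheses and also lower the degree.

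\begin{thm}\label{main}
Let $G$ be any graph with $\omega(G)<\Delta(G)$.
\begin{enumerate}
\item[(a)] If $\Delta(G)\ge45$, then $\chip(G)\le\Delta(G)-1$.
\item[(b)] If $\Delta(G)\ge30$, then $\chil(G)\le\Delta(G)-1$.
\end{enumerate}
\end{thm}

The proof in \cite{CR17} uses the structure theorem for quasi-line graphs to reduce to line graphs. We reduce instead to graphs with small cliques. In Section~\ref{reduction} we use the graph polynomial to show that a minimal counterexample has an induced subgraph with minimum degree at least $\Delta-2$ and clique number at most 20. In Section~\ref{small} we show that no such subgraph can occur. For (a) we construct a strategy for Painter. For (b) we average over all colorings that miss one vertex and over all subsets of the colors.

We do not settle Conjecture~\ref{conj}. Our results leave out $9\le\Delta\le44$ for $\chip$, and $9\le\Delta\le29$ for $\chil$. The reduction needs only $\Delta\ge30$; the number 45 comes from Section~\ref{online}.

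\subsection{Definitions}
Graphs are finite and simple unless called multigraphs. We write $d_X(v)$ for the number of neighbors of $v$ in $X$, and $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$. A \emph{non-edge} is a pair of distinct nonadjacent vertices.

Online list-coloring~\cite{Sch09,Zhu} is the following game. Each vertex $v$ starts with $f(v)$ tokens. In each round, Lister marks a nonempty set of uncolored vertices, each of which pays a token, and Painter colors an independent set of marked vertices. Painter loses if a round begins with an uncolored vertex that has no token. The graph is \emph{$f$-paintable} if Painter can always color all of it; this implies that it is $f$-choosable. The least constant $f$ for which $G$ is $f$-paintable is $\chip(G)$.

A \emph{demand} is a function $s:V(H)\to\mathbb{Z}$, and $(H,s)$ is \emph{paintable} if $H$ is $(d_H+1-s)$-paintable. We write $d_1$ for the function $d_H-1$, which corresponds to $s\equiv2$. A graph is \emph{$d_1$-free} if none of its nonempty induced subgraphs is $d_1$-paintable.

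Fix an integer $\Delta$. A nonempty graph $G$ with maximum degree at most $\Delta$ is \emph{irreducible} if no nonempty induced subgraph $H$ is $f_H$-paintable, where $f_H(v)=d_H(v)-1+\Delta-d_G(v)$. This is a variant of the notion of BK-free in \cite{CR17}. An irreducible graph is $d_1$-free, has minimum degree at least $\Delta-1$, and is not $(\Delta-1)$-paintable.

\subsection{Coloring from Polynomials, Kernels, and Non-edges}
We use the same letter for a vertex and its variable. The \emph{graph polynomial} $g_H$ of a multigraph $H$ is the product of $u-v$ over all edges $uv$; its sign will not matter. The next theorem is due to Alon and Tarsi for lists, and to Schauz for the game.

\begin{thm}[\cite{AT,Sch10}]\label{AT}
If $g_H$ has a monomial in which each $v$ has exponent less than $f(v)$, then $H$ is $f$-paintable.
\end{thm}

We also need the case $f=d_1$ of the main lemma of Kierstead and Rabern~\cite{KR}, which rests on a kernel argument of Kostochka and Yancey~\cite{KY}.

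\begin{lem}[\cite{KR}]\label{kernel}
Let $A$ and $B$ be disjoint vertex sets in a $d_1$-free graph, not both empty. If $A$ is independent, then $e(A,B)<2|A|+2|B|$.
\end{lem}

In list-coloring, a standard way to save a color is to use it on both ends of a non-edge. Parts (b) and (c) below are online forms of this idea; compare \cite{BL,CR16}.

\begin{lem}\label{moves}
Let $s$ be a demand on $H$, and let $f=d_H+1-s$. If one of the following operations yields a paintable pair, then $(H,s)$ is paintable.
\begin{enumerate}
\item[(a)] Delete a vertex $u$ with $f(u)\ge1$.
\item[(b)] Delete nonadjacent vertices $u,u'$ with $f(u),f(u')\ge1$, and lower by $1$ the demand of one common neighbor $w$ with $f(u)+f(u')>f(w)$.
\item[(c)] Delete nonadjacent vertices $u,u'$ with demands at most $2$ and at least four common neighbors, and lower by $1$ the demand of every common neighbor.
\end{enumerate}
\end{lem}
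\begin{proof}
Painter follows her strategy for the smaller graph, but she sometimes \emph{hides} marked vertices from it. She can afford to hide a vertex once for each deleted neighbor, except that a vertex with lowered demand can be hidden only once. In (a), she colors $u$ when it is first marked, and hides its marked neighbors in that round.

In (b), she colors whichever of $u,u'$ are marked and hides their marked neighbors, with one exception. If $w$ and exactly one of $u,u'$ are marked, and the latter is not paying its last token, then she leaves it uncolored. Suppose that $w$ is hidden twice. Then $u$ and $u'$ pay all of their tokens, in $f(u)+f(u')$ different rounds, and $w$ is marked in all of these. So before the last of them, $w$ has been marked at least $f(w)$ times and hidden once. The smaller strategy has therefore colored $w$ already, a contradiction.

In (c), if both $u$ and $u'$ are marked, she colors both and hides their marked neighbors. Suppose that only one is marked. If it is paying its last token, she colors it and hides its marked neighbors. Otherwise she lets the smaller strategy respond, and colors the vertex too if none of its neighbors was just colored. Suppose that a common neighbor $w$ is hidden twice. Then $u$ and $u'$ pay all of their tokens in different rounds. In all but two of these rounds, a vertex of $(N(u)\cup N(u'))-w$ is colored. So
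\[
d(u)+d(u')-4\le f(u)+f(u')-2\le|N(u)\cup N(u')|-1\le d(u)+d(u')-5,
\]
a contradiction.
\end{proof}

\begin{lem}\label{local}
Let $w$ be a vertex of a $d_1$-free graph, and let $C\subseteq N(w)$. If a non-edge $yy'$ in $C$ has three common neighbors in $C$, then no non-edge in $C-\{y,y'\}$ has three common neighbors in $C-\{y,y'\}$.
\end{lem}
\begin{proof}
Suppose that $zz'$ is such a non-edge. Let $H$ be induced by $w,y,y',z,z'$ and the two triples of common neighbors, with demand 2 everywhere. Apply Lemma~\ref{moves}(c) to $yy'$ and then to $zz'$. Now $w$ has demand 0, and every other remaining vertex is adjacent to $w$ and has demand at most 1. By Lemma~\ref{moves}(a) we can delete them all, ending with $w$. So $H$ is $d_1$-paintable, a contradiction.
\end{proof}

\section{Reduction to Graphs with Small Cliques}\label{reduction}
This section is devoted to the following theorem.

\begin{thm}\label{reduce}
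If $\Delta\ge30$ and $G$ is irreducible with $\omega(G)<\Delta$, then $G$ has a nonempty induced subgraph $Y$ with $\delta(Y)\ge\Delta-2$ and $\omega(Y)\le20$.
\end{thm}

We will choose a triangle in each of a family of large cliques and eliminate its variables from $g_G$. This costs the rest of the clique nothing, and it costs the outside neighbors three units of degree in total. Section~\ref{triangle} describes this cost, Section~\ref{near} treats the largest cliques, and Section~\ref{all} chooses the triangles.

\subsection{Handling a single triangle}\label{triangle}
Let $e_i$ be the $i$th elementary symmetric polynomial. For multisets of variables $X_a,X_b,X_c$, let
\[
\Phi=\Phi(X_a,X_b,X_c)=\det\big(1,\ e_1(X_v),\ e_2(X_v)\big)_{v\in\{a,b,c\}}.
\]
This is zero or a homogeneous cubic.

\begin{lem}\label{eliminate}
Let $T=\{a,b,c\}$ induce a triangle in a loopless multigraph $H$, with each $v\in T$ of degree $\Delta$. Let $X_v$ be the multiset of neighbors of $v$ outside $T$. The coefficient of $(abc)^{\Delta-2}$ in $g_H$ is $\pm\Phi\cdot g_{H-T}$.
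\end{lem}
\begin{proof}
Let $q_v=\prod_{u\in X_v}(v-u)$. By the Vandermonde identity, the edges meeting $T$ contribute $\pm\det(q_v,\,vq_v,\,v^2q_v)_{v\in T}$. The coefficient of $v^{\Delta-2}$ in row $v$ is $(1,-e_1(X_v),e_2(X_v))$.
\end{proof}

Adding a variable $z$ to $X_v$ changes its row $(1,e_1,e_2)$ by $z\cdot(0,1,e_1)$. So column operations show that \emph{deleting a variable common to $X_a,X_b,X_c$ does not change $\Phi$}. When the $X_v$ are sets, linearity in the rows also gives the following facts, in which brackets denote coefficients.
\begin{enumerate}
\item[(1)] If $z$ lies in just $X_a$ and $X_b$, then $[z^2]\Phi=\pm(e_1(X_a)-e_1(X_b))$.
\item[(2)] If $z$ and $z'$ lie in just $X_a$, then $[zz']\Phi=\pm(e_1(X_b)-e_1(X_c))$.
\item[(3)] If $z$ lies in just $X_a$, and $z'$ in just $X_a$ and $X_b$, then $[z(z')^2]\Phi=\pm1$.
\item[(4)] If $z$ lies in just $X_a$, and $z'$ in just $X_b$, then $[zz']\Phi=\pm(e_1(X_a-z)-e_1(X_b-z'))$.
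\end{enumerate}

\begin{lem}\label{degree}
Let $X_a,X_b,X_c$ be sets of equal size with $X_a\cap X_b\cap X_c=\emptyset$ and $\Phi\ne0$. Let $P$ be a subset of their union that meets each in at most two variables. Then $\Phi$ has degree at least $|P|/2$ in the variables of $P$.
\end{lem}
\begin{proof}
Since $\Phi\ne0$, the sets are distinct and have size at least 2. Suppose that some $z\in P$ lies in two sets, say $X_a$ and $X_b$. By (1) the degree is at least 2. It is 3 unless $X_a\cap P=X_b\cap P$, in which case $|P|\le4$.

So assume that each variable of $P$ lies in just one set. By (2) or (3), each of them appears in $\Phi$, which settles the case $|P|\le2$. If one set has two variables of $P$ and another has at least one, then (2) gives degree 3. In the remaining case each set has exactly one. The sets $X_v\setminus P$ are nonempty and have no common element, so they are not all equal. Now (4) gives degree at least 2.
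\end{proof}

When the variables are linearly ordered, the \emph{lexicographic} order on monomials compares the exponents of the latest variable first.

\begin{lem}\label{triple}
Let $(X_v)_{v\in R}$ be $n$-element sets of linearly ordered variables, with $|R|\ge9$. Suppose that no four are equal and that $|\bigcap_{v\in R}X_v|\le n-2$. Then there are $a,b,c\in R$ with $\Phi\ne0$ such that any variable whose square divides the lexicographically leading monomial of $\Phi$ lies in $X_v$ for at least four $v\in R$.
\end{lem}
\begin{proof}
Let $z$ be the latest variable that lies in some but not all of the sets. No later variable can appear in $\Phi$. Let $R_1=\{v:z\in X_v\}$ and $R_0=R\setminus R_1$. If $|R_1|\ge4$, choose $a,b\in R_1$ with $X_a\ne X_b$, and choose $c\in R_0$. By (1), $z^2$ divides the leading monomial, and we are done.

So assume $|R_1|\le3$, and let $J=\bigcap_{v\in R_0}X_v$. Since $|R_0|\ge6$, we have $|J|\le n-1$. If $X_a-z\subseteq J$ for every $a\in R_1$, then $J$ has size $n-1$ and lies in every set, contrary to hypothesis. So choose $a\in R_1$ with $(X_a-z)\setminus J\ne\emptyset$, and let $z'$ be the latest variable in this difference.

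If $z'\in X_v$ for at most two $v\in R_0$, choose $b,c\in R_0$ with $z'\notin X_b\cup X_c$ and $X_b\ne X_c$. Otherwise $z'$ lies in at least four of the sets, and we choose $b,c\in R_0$ with $z'\in X_b\setminus X_c$. By (2) or (3), some monomial of $\Phi$ is divisible by $zz'$. So if the leading monomial is not squarefree, then it is $zu^2$ with $u$ no earlier than $z'$. We have
\[
[z]\Phi=\pm\big(e_1(X_a-z)(e_1(X_b)-e_1(X_c))-e_2(X_b)+e_2(X_c)\big),
\]
so $u$ lies in $X_a-z$ and in exactly one of $X_b,X_c$. Hence $u\notin J$, and $u=z'$. Since $z'\in X_b\cup X_c$, we made the second choice above, so $u$ lies in at least four of the sets.
\end{proof}

\subsection{Handling cliques of size $\Delta-1$}\label{near}
For the rest of Section~\ref{reduction}, let $\Delta$ and $G$ be as in Theorem~\ref{reduce}.

\begin{lem}\label{common}
Let $R$ be a clique with $|R|\ge4$, and let $S=\bigcap_{v\in R}N[v]$. Then $|S|\le\Delta$. If $|S|=\Delta$, then $R$ lies in a clique of size $\Delta-1$.
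\end{lem}
\begin{proof}
Assume $|S|\ge\Delta$. Lemma~\ref{local}, applied with $w\in R$, shows that $S$ has no two disjoint non-edges. So its non-edges form a star or a triangle. A triangle would give three independent vertices with six common neighbors, contradicting Lemma~\ref{kernel}. Thus $S$ has a clique of size $|S|-1$ that contains $R$, and both statements follow.
\end{proof}

For a clique $K$ of size $\Delta-1$, let $\widehat K$ consist of all vertices with at least $\Delta-12$ neighbors in $K$.

\begin{lem}\label{hats}
Each $\widehat K$ has at most one vertex outside $K$. Any two sets $\widehat K$ and $\widehat{K'}$ are equal or disjoint.
\end{lem}
\begin{proof}
Two vertices of $\widehat K\setminus K$ would have at least $\Delta-23\ge4$ common neighbors in $K$. Taking these as $R$ contradicts Lemma~\ref{common}.

Suppose that $K\ne K'$ and $v\in\widehat K\cap\widehat{K'}$. Since $2(\Delta-12)>\Delta$, some neighbor of $v$ lies in $K\cap K'$. Hence $|K\cup K'|\le\Delta+1$, so $|K\cap K'|\ge\Delta-3$. Thus both $\widehat K$ and $\widehat{K'}$ contain $K\cup K'$, and by the first statement both equal it.
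\end{proof}

\subsection{Handling all large cliques at once}\label{all}
We choose the triangles with the following theorem of Haxell; this form appears in \cite[Theorem~2.1]{CHKW}. See King~\cite{King} for an earlier use of independent transversals to deal with large cliques.

\begin{thm}[\cite{Haxell}]\label{IT}
Let the vertices of a graph be partitioned into nonempty classes. If no independent set meets every class, then for some $k\ge1$ there are $k$ classes and a set $D$ of at most $2(k-1)$ vertices such that each vertex in these classes has a neighbor in $D$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{reduce}]
Suppose that no such $Y$ exists. We will find a monomial of $g_G$ with all exponents at most $\Delta-2$. By Theorem~\ref{AT}, this contradicts irreducibility. Form $G^+$ by attaching a pendant \emph{dummy} vertex to each vertex of degree $\Delta-1$. From now on we take neighborhoods in $G^+$, so each vertex of $G$ has degree $\Delta$.

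Let $\BB_0$ consist of all sets $\widehat K$, together with a maximal family of disjoint 21-cliques that avoid them. Its members, which we call \emph{blocks}, are disjoint. A block of size $\Delta$ is \emph{special}. All other blocks are cliques, and are \emph{regular}. For each special block, fix a clique $K$ of size $\Delta-1$ with $\widehat K$ equal to the block. Let $y^*$ be its other vertex, and fix $y\in K$ nonadjacent to $y^*$.

Given $\BB\subseteq\BB_0$, start with the dummies and the vertices in blocks of $\BB$. Repeatedly add a vertex that has three neighbors in the current set, or two neighbors among the vertices added so far. We say that $\BB$ \emph{spans} if this process reaches every vertex. For $\BB_0$, the unreached vertices induce a graph with no 21-clique in which each vertex has degree at least $\Delta-2$. So $\BB_0$ spans. Fix a minimal spanning family $\BB$, and discard all other blocks. Let $Z$ be the set of added vertices.

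A vertex of a regular block is \emph{eligible} if at most two of its neighbors are dummies or lie in other blocks. In a special block, the eligible vertices are the neighbors of $y^*$ in $K$. Each such vertex $a$ has exactly one neighbor $a'$ outside its block.

\claim{1}{Each regular block $B$ has at most one ineligible vertex, and has none if $|B|=\Delta-1$.}
The second statement follows from the degrees. If $B$ has two ineligible vertices, then the process for $\BB-B$ adds both of them, then the rest of $B$, and then $Z$. This contradicts the minimality of $\BB$.

\medskip
Order the vertices so that $Z$ comes first, in the reverse of the order in which it was added. Compare monomials by their degree in the variables outside $Z$, breaking ties lexicographically. Leading monomials in this order are multiplicative, and the leading monomial of $u-v$ is the later variable.

For each block $B$ we now define its \emph{options} $O\subseteq B$. Each option has a nonzero polynomial $\Phi_O$, with leading monomial $m_O$.
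\begin{itemize}
\item Suppose that $B$ is regular, and let $X_v=N(v)\setminus B$. An option is a triple $O=\{a,b,c\}$ of eligible vertices such that $\Phi_O=\Phi(X_a,X_b,X_c)$ is nonzero, and each $u\in Z$ with $u^2\mid m_O$ has at least four neighbors in $B$.
\item Suppose that $B$ is special. An option is a pair $O=\{a,b\}$ of eligible vertices such that $a'\ne b'$, and $\{a',b'\}$ is not the pair $\{y,y^*\}$ of any special block. We let $\Phi_O=a'-b'$.
\end{itemize}
The degree of $\Phi_O$ in a variable $u$ is at most $\min\{2,d_O(u)\}$, and is 0 if $u\in B$.

\claim{2}{For every set $F$ of at most 11 vertices, each block $B$ has an option disjoint from $F$.}
Let $R$ be the set of eligible vertices in $B\setminus F$. If $B$ is special, then $|R|\ge\Delta-23\ge7$. By Lemma~\ref{common}, the map $a\mapsto a'$ takes each value at most three times. So it takes at least three values on $R$, and some two of them give an option.

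Now let $B$ be regular. By Claim 1, $|R|\ge9$. The sets $X_v$ have size $n=\Delta+1-|B|$, and no four are equal, by Lemma~\ref{common}. Suppose that those with $v\in R$ have $n-1$ common elements. If $|B|=21$, then Lemma~\ref{common} puts $R$ in a clique of size $\Delta-1$, contrary to the choice of $\BB_0$. If $|B|=\Delta-1$, then a vertex outside $B$ has at least $|R|\ge\Delta-12$ neighbors in $B$, which contradicts that $B$ is regular.

So Lemma~\ref{triple} gives a triple $O\subseteq R$. Suppose that $u\in Z$ and $u^2\mid m_O$. Then $\Phi_O$ has degree at most 1 in the variables outside $Z$. These variables are the latest, so $m_O$ is also the lexicographically leading monomial. Hence $d_B(u)\ge4$, and $O$ is an option.

\medskip
Call $u\in Z$ \emph{safe} if it has two later neighbors in $Z$, or four neighbors in one block. For every other $u\in Z$, fix a set $\Gamma(u)$ of three later neighbors. An option $O$ \emph{uses} such a vertex $u$ if $u\mid m_O$ and $O$ meets $\Gamma(u)$. Two options of different blocks \emph{conflict} if an edge joins them or if they use the same vertex.

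\claim{3}{We can choose one option from each block so that no two conflict.}
For an option $O$, let $F_O$ consist of the eligible neighbors of $O$ in other blocks, together with the sets $\Gamma(u)\setminus O$ for all $u$ that $O$ uses. Every option that conflicts with $O$ meets $F_O$.

We show that $|F_O|\le6$. For a special block, $|F_O|\le2+2$. For a regular block, delete the variables common to $X_a,X_b,X_c$, and let $P$ be the set of remaining variables outside $Z$. Each $X_v$ has at most two variables in $P$, since $v$ is eligible. An eligible vertex of another block is not adjacent to all of $O$, so it lies in $P$ if it has a neighbor in $O$. By Lemma~\ref{degree}, $m_O$ has degree at most $3-|P|/2$ in $Z$. Hence $|F_O|\le|P|+2(3-|P|/2)=6$.

If the claim fails, apply Theorem~\ref{IT} to the conflict graph to get $k$ blocks and a set $D$ of options. The union of the sets $F_O$ with $O\in D$ has size at most $12(k-1)$, so one of the $k$ blocks has at most 11 vertices in it. By Claim 2, this block has an option that conflicts with no member of $D$, a contradiction.

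\claim{4}{The polynomial $g_G$ has a monomial with all exponents at most $\Delta-2$.}
Fix options as in Claim 3. Call a polynomial \emph{good on $V$} if it has a monomial in which each variable of $V$ has exponent at most $\Delta-2$. A divisor of a polynomial that is good on $V$ is good on $V$. Also, $g$ is good on $V$ if $[v^j]g$ is good on $V-v$ for some $j\le\Delta-2$. We start with $g_{G^+}$ and $V=V(G)$.

First we remove the special blocks. (This is a polynomial version of the reduction, used for example in \cite{Reed}, that deletes a near-clique and adds an edge.) Let $\{a,b\}$ be the chosen option of a special block, and let $p,q$ be the neighbors of $y$ outside $K$. Apply Lemma~\ref{eliminate} to $\{a,b,y\}$. The other vertices of $K$ cancel, and a direct calculation gives
\[
\Phi(\{y^*,a'\},\{y^*,b'\},\{p,q\})=(b'-a')(y^*-p)(y^*-q).
\]
So we obtain the polynomial of the multigraph in which $a,b,y$ are deleted, the edges $yp,yq$ are moved from $y$ to $y^*$, and the edge $a'b'$ is added.

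Do this for each special block in turn, with $a',b',p,q$ denoting the current ends of the corresponding edges. No edge joins two chosen options, so each triangle still has the required form when we reach it. By the definition of an option, no loop arises. Afterwards, each remaining vertex of each $K$ has degree $\Delta-3$, and each $y^*$ has degree $\Delta$. Taking the coefficient of the highest power of a variable simply deletes that vertex. We delete in this way the remaining vertices of the cliques $K$, and then the vertices $y^*$. Each exponent used is at most $\Delta-2$.

Now $V$ contains no vertex of a special block. The current polynomial divides the product of two polynomials. One is the product of $\Phi_O$ over the chosen options of special blocks. The other is the product of the factors for all edges of $G^+$ that avoid the special blocks or meet a chosen triple. We pass to this multiple and apply Lemma~\ref{eliminate} to each chosen triple. We can do so because no $\Phi_O$ involves a vertex of a chosen option. The result is
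\[
\pm\, g_{G'}\prod_O\Phi_O,
\]
where $O$ runs over all chosen options, and $G'$ is $G^+$ without the special blocks and the chosen triples. We check the exponent of each $u\in V(G')\cap V(G)$ in its leading monomial.

If $u$ lies in a regular block, then the three edges from $u$ to the option of that block contribute nothing. So its exponent is at most $\Delta-3$. If $u\in Z$ has $\ell$ later neighbors, then its exponent is $\Delta-\ell+\sum_O\deg_u m_O$. When $u$ is safe, the bound $\deg_um_O\le\min\{2,d_O(u)\}$ shows that the sum is at most $\ell-2$. Otherwise each $\deg_um_O$ is at most 1. Among the options with $u\mid m_O$, at most one meets $\Gamma(u)$, and each of the others contains a later neighbor of $u$ outside $\Gamma(u)$. So the sum is at most $1+(\ell-3)$. This proves the claim and the theorem.
\end{proof}

\section{Graphs with Small Cliques}\label{small}
It remains to rule out the subgraph $Y$ given by Theorem~\ref{reduce}. We do this first for online list-coloring, and then with a better constant for list-coloring.

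\subsection{Handling online lists}\label{online}
We will apply Lemma~\ref{moves}(b) to many disjoint non-edges, which we find with the topological version of Hall's Theorem. For a simplicial complex $\CC$, let $\eta(\CC)$ be the least $i$ with $\widetilde H_{i-1}(\CC;\mathbb{Q})\ne0$, or $\infty$ if there is none. Always $\eta\ge0$. If $\CC$ has a vertex then $\eta\ge1$, and if it is also connected then $\eta\ge2$. By the K\"unneth formula, $\eta$ is additive under joins. The deficiency form below is stated in \cite{ABBSZ}.

\begin{thm}[\cite{AH,Mesh}]\label{hall}
Let the vertices of $\CC$ be partitioned into $m$ classes, and let $d\ge0$. Suppose that, for each $k$, every union of $k$ classes induces a subcomplex with $\eta\ge k-d$. Then $\CC$ has a face with $m-d$ vertices, all in different classes.
\end{thm}

\begin{thm}\label{paint}
No nonempty graph $Y$ with $\delta(Y)\ge43$ and $\omega(Y)\le20$ is $d_1$-free.
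\end{thm}
\begin{proof}
Suppose that $Y$ is $d_1$-free. Following Lov\'asz~\cite{Lov}, choose $W\subseteq V(Y)$ to maximize $\frac{27}{2}|W|-|E(Y[W])|$, and let $U=V(Y)\setminus W$. Each $u\in U$ has $d_W(u)\ge14$. Each $w\in W$ has $d_W(w)\le13$, and hence $d_U(w)\ge30$. Let $I_1$ be a maximal independent subset of $W$, and let $I_2$ be a maximal independent subset of $W\setminus I_1$.

\claim{1}{Each $w\in W$ has a set $C_w$ of at least 19 neighbors in $U$ such that the complement of $Y[C_w]$ is 8-connected.}
By Lemma~\ref{local}, there is a set $C\subseteq N(w)\cap U$ with $|C|\ge28$ such that each non-edge in $C$ has at most two common neighbors in $C$. Repeatedly remove from $C$ a vertex with at most seven nonneighbors among the other remaining vertices.

Suppose that this happens ten times, and let $Q$ consist of the first ten vertices removed. Any two vertices of $Q$ have at least $18-14$ common neighbors in $C\setminus Q$, so $Q$ is a clique. The vertices of $C$ adjacent to all of $Q$ are pairwise adjacent, so they form a clique with $Q$ and $w$. Thus $C\setminus Q$ has $t\ge28-19=9$ vertices with a nonneighbor in $Q$, and each of these has at most two neighbors in $Q$. Counting edges gives $10(t-7)\le2t$, which is false for $t\ge9$.

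So the process stops with a set $C_w$ of at least 19 vertices, each with at least eight nonneighbors in $C_w$. Delete at most seven of them. The complement of what remains has at least 12 vertices, and none is isolated. If it is disconnected, then its smallest component contains a non-edge of $Y$ with at least six common neighbors in $C$, a contradiction.

\claim{2}{We can assign two non-edges in $C_w$ to each $w\in I_1$, and one to each $w\in I_2$, so that all assigned non-edges are disjoint.}
View the complement of $Y[C_w]$ as a 1-dimensional complex. Let $\CC$ be the join of two copies of it for each $w\in I_1$ and one copy for each $w\in I_2$. So $\CC$ has $r=2|I_1|+|I_2|$ factors. Let $U'$ be the union of these sets $C_w$, and let the copies of each $u\in U'$ form a class.

Fix $N\subseteq U'$. Let $\ell(w)=2$ if $C_w\subseteq N$, let $\ell(w)=0$ if $|C_w\cap N|\le7$, and let $\ell(w)=1$ otherwise. By Claim 1, after we delete the classes of $N$, each factor for $w$ has $\eta\ge2-\ell(w)$. Also $d_N(w)\ge6\ell(w)+2$ whenever $\ell(w)>0$. Applying Lemma~\ref{kernel} to $\{w\in I_i:\ell(w)>0\}$ and $N$ gives $\sum_{w\in I_i}\ell(w)\le|N|/3$ for $i=1,2$. So
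\[
2\sum_{w\in I_1}\ell(w)+\sum_{w\in I_2}\ell(w)\le|N|.
\]
Taking $N=U'$ shows that $d=|U'|-2r$ is nonnegative. In general, the classes of $U'\setminus N$ induce a subcomplex with $\eta\ge2r-|N|=|U'\setminus N|-d$. By Theorem~\ref{hall}, $\CC$ has a face with $2r$ vertices in different classes. This face consists of one edge from each factor, which proves the claim.

\medskip
For $J\subseteq I_1\cup I_2$, let $S_J$ be the union of the non-edges assigned to vertices of $J$.

\claim{3}{Each nonempty $J\subseteq I_1\cup I_2$ has a vertex with at most 13 neighbors in $S_J$.}
Otherwise Lemma~\ref{kernel} gives $14|J\cap I_i|<2|J\cap I_i|+2|S_J|$, so $|J\cap I_i|<|S_J|/6$ for $i=1,2$. This contradicts $|S_J|=4|J\cap I_1|+2|J\cap I_2|$.

\claim{4}{$Y$ is $d_1$-paintable.}
Start with demand 2 everywhere, and apply Lemma~\ref{moves}. First delete the vertices of $U$ that lie in no assigned non-edge. Then treat the vertices of $I_1\cup I_2$ one at a time. By Claim 3, we can always choose an untreated $w$ with at most 13 remaining neighbors in $U$. It has degree at most 26 and demand 2, so $f(w)\le25$. Each remaining $u\in U$ has $f(u)\ge13$. So Lemma~\ref{moves}(b) lets us delete a non-edge assigned to $w$ and lower the demand of $w$. This decreases $f(w)$, so if $w\in I_1$ we can do the same with its second non-edge.

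Now only $W$ remains, with demand 0 on $I_1$, demand 1 on $I_2$, and demand 2 elsewhere. Delete $W\setminus(I_1\cup I_2)$, then $I_2$, and then $I_1$. By the maximality of $I_1$ and $I_2$, each vertex has degree at least its demand when it is deleted, so Lemma~\ref{moves}(a) applies. This proves the claim, and contradicts that $Y$ is $d_1$-free.
\end{proof}

\subsection{Handling fixed lists}
When the lists are known in advance, we can move an uncolored vertex around the graph. This idea goes back to Catlin and to Mozhan, and it underlies \cite{RV,Wang}, where the history is discussed. Those proofs minimize a potential for a fixed split of the colors. We use a random split instead, and average.

A \emph{Gallai tree} is a connected graph whose blocks (now in the usual sense) are cliques and odd cycles. Borodin~\cite{Bor} and Erd\H{o}s, Rubin, and Taylor~\cite{ERT} proved that every other connected graph is colorable from any lists with $|L(v)|\ge d(v)$ for all $v$.

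\begin{thm}\label{choose}
Every graph $Y$ with $\delta(Y)\ge28$ and $\omega(Y)\le20$ is $d_1$-choosable.
\end{thm}
\begin{proof}
Suppose that $Y$ has no $L$-coloring, where $|L(v)|=d_Y(v)-1\ge27$ for all $v$. Let $H$ be a minimal induced subgraph with no $L$-coloring. From now on we work in $H$.

A \emph{state} is a pair $\sigma=(v,\varphi)$, where $\varphi$ is an $L$-coloring of $H-v$; we call $v$ its \emph{hole}. Every color of $L(v)$ appears on $N(v)$. If $d(v)=|L(v)|+1$, then the multiset of colors on $N(v)$ consists of $L(v)$ and one extra color, which we call $r(\sigma)$. If $d(v)=|L(v)|$, let $r(\sigma)=*$, a symbol in no list. Let $M(\sigma)=\{u\in N(v):\varphi(u)\ne r(\sigma)\}$, and note that $|M(\sigma)|\ge26$.

For $u\in M(\sigma)$, the color $\varphi(u)$ lies in $L(v)$ and appears only once on $N(v)$. Transferring it from $u$ to $v$ gives a state $\sigma^u$ with hole $u$. We call $(\sigma,u)$ a \emph{move}. Note that $r(\sigma^u)\ne\varphi(u)$ and $(\sigma^u)^v=\sigma$.

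Adjacent vertices $u,y\in M(\sigma)$ are \emph{partners} at $\sigma$ if $r(\sigma^u)\ne\varphi(y)$ and $r(\sigma^y)\ne\varphi(u)$. In this case $y\in M(\sigma^u)$. The states $(\sigma^u)^y$ and $\sigma^y$ differ only by exchanging the colors of $u$ and $v$, so
\begin{equation}\label{same}
r((\sigma^u)^y)=r(\sigma^y).\tag{$\dagger$}
\end{equation}
Let $t(\sigma,u)$ be the number of partners of $u$ at $\sigma$.

\claim{1}{The partners of $u$ at $\sigma$ are pairwise adjacent. In particular, $t(\sigma,u)\le18$.}
Suppose that $y$ and $z$ are nonadjacent partners of $u$. Since $r(\sigma^z)\ne\varphi(u)$, the color $\varphi(u)$ lies in $L(z)$, and $u$ is the only neighbor of $z$ with this color in $\sigma^z$. By \eqref{same}, we can move the hole from $v$ to $u$, then to $y$, and back to $v$. This exchanges the colors of $u$ and $y$. Now move the hole to $z$. No neighbor of $z$ has color $\varphi(u)$, so we can color $H$, a contradiction.

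\claim{2}{Every state $\sigma$ satisfies $\sum_{u\in M(\sigma)}(54-t(\sigma,u))\ge960$.}
If $|M(\sigma)|\ge27$, then the sum is at least $27\cdot36=972$. So assume $|M(\sigma)|=26$. By Claim 1, nonadjacent $y,z\in M(\sigma)$ have $t(\sigma,y)+t(\sigma,z)\le24$. Thus the vertices with at least 13 partners form a clique together with the hole, and there are at most 19 of them. So the sum is at least $19\cdot36+7\cdot42=978$.

\medskip
Let $A$ be a set of colors, possibly containing $*$. A state $\sigma$ is \emph{active} if $r(\sigma)\notin A$. A move $(\sigma,u)$ is active if $\sigma$ and $\sigma^u$ are active and $\varphi(u)\in A$. Let $n_0$ and $n_1$ count the active states and the active moves. Let $n_2$ count the ordered triples $(\sigma,u,y)$ such that $u$ and $y$ are adjacent and both $(\sigma,u)$ and $(\sigma,y)$ are active.

\claim{3}{We have $27n_1-2n_2\le120n_0$, with strict inequality if $n_0>0$.}
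The active moves define a graph on the active states, and we prove the strict inequality for each component. All states $(v,\varphi)$ in a component have the same set $X=\{v\}\cup\varphi^{-1}(A)$.

Consider any state with this set $X$ and with hole $x$. If $d(x)=|L(x)|+1$, then the state is active exactly when $d_X(x)=|L(x)\cap A|$. If $d(x)=|L(x)|$, then this equality always holds, and the state is active exactly when $*\notin A$. So activity depends only on $x$. Call $x\in X$ \emph{tight} if it satisfies the relevant condition. From an active state, the active moves lead exactly to the tight neighbors of the hole.

Hence the holes in our component form a component $T$ of the graph induced by the tight vertices. Moves are reversible, so each vertex of $T$ is the hole of equally many of these states. Fix one of the states and uncolor $T$. Each $x\in T$ now has at least $d_T(x)$ available colors in $L(x)\cap A$. Since $H$ has no $L$-coloring, $T$ is a Gallai tree.

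Give each ordered pair of adjacent vertices of $T$ the weight $27-2\tau$, where $\tau$ is the number of their common neighbors in $T$. A complete block with $j$ vertices has weight $j(j-1)(31-2j)\le120(j-1)$. A block that is a cycle of length $j\ge5$ has weight $54j\le120(j-1)$. So the total weight is at most $120(|T|-1)<120|T|$, which proves the claim.

\medskip
Now put each color, and $*$, into $A$ independently with probability $\frac12$. Let $n$ be the number of states, so $n>0$ and $\mathbb{E}n_0=n/2$. Let $\epsilon(\sigma,u)=1$ if $r(\sigma)=r(\sigma^u)$, and let $\epsilon(\sigma,u)=0$ otherwise. A move is active with probability $(1+\epsilon)/8$.

A triple $(\sigma,u,y)$ can be counted by $n_2$ only if $u$ and $y$ are partners. In that case it is counted with probability $(1+k)/32$, where $k\in\{0,1,3\}$ is the number of equal pairs among $r(\sigma),r(\sigma^u),r(\sigma^y)$. By \eqref{same}, the map $(\sigma,u,y)\mapsto(\sigma^u,y,v)$ permutes the triples of partners and rotates these three values. So each of the three equalities holds for equally many triples. Thus $\mathbb{E}n_2=\frac1{32}\sum t\,(1+3\epsilon)$, where the sum is over all moves. By Claims 1 and 2,
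\[
\mathbb{E}(27n_1-2n_2)=\frac1{16}\sum\big((54-t)+\epsilon(54-3t)\big)\ge60n=120\,\mathbb{E}n_0.
\]
This contradicts Claim 3.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that (a) fails for some graph. Let $\Delta$ be its maximum degree, and let $G$ be a minimal induced subgraph that is not $(\Delta-1)$-paintable. Suppose that a nonempty induced subgraph $H$ of $G$ is $f_H$-paintable. In each round, Painter responds on $G-H$, and then on those marked vertices of $H$ with no neighbor just colored. A vertex $v$ of $H$ is passed over at most $d_G(v)-d_H(v)$ times, so she wins, a contradiction. Thus $G$ is irreducible. By Theorem~\ref{reduce}, it has a nonempty induced subgraph $Y$ with $\delta(Y)\ge43$ and $\omega(Y)\le20$. But $Y$ is $d_1$-free, contradicting Theorem~\ref{paint}.

For (b), let $G$ be a minimal induced subgraph that is not $(\Delta-1)$-choosable. No nonempty induced subgraph $H$ is $f_H$-choosable, since otherwise every list-coloring of $G-H$ would extend to $G$. In particular, $G$ is irreducible. Theorem~\ref{reduce} gives $Y$ with $\delta(Y)\ge28$ and $\omega(Y)\le20$. By Theorem~\ref{choose}, $Y$ is $f_Y$-choosable, a contradiction.
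\end{proof}

\begin{cor}
Every graph $G$ with $\Delta(G)\ge45$ has $\chip(G)\le\max\{\omega(G),\Delta(G)-1\}$. The same bound holds for $\chil(G)$ when $\Delta(G)\ge30$.
\end{cor}
\begin{proof}
If $\omega(G)<\Delta(G)$, apply Theorem~\ref{main}. If $\omega(G)=\Delta(G)$, apply the online version of Brooks' Theorem~\cite{HKS}. Otherwise, color greedily.
\end{proof}

\end{document}
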